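\documentclass[11pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm, mathtools, microtype}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inv}[1]{\bar{#1}}
\newcommand{\E}[1]{E_{#1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hK}{\widehat{\mathcal{K}}}
\DeclareMathOperator{\spec}{spec}

\title{The low spectrum of high-rank $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

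\allowdisplaybreaks

\begin{document}

\begin{abstract}
Property~(T) for $\SAut(F_n)$ means that the spectrum of the Laplacian, taken over all unitary representations, has a gap above $0$. We show that this is only the first of many gaps: as $n\to\infty$, the rescaled spectrum converges to the discrete set $\{0,1,\frac32,2,\frac52,\dots\}$. For $\SL(n,\Z)$ the limit is the set of nonnegative integers. We also prove a strengthening of property~(T) that is uniform in the rank. If the Nielsen generators move a unit vector by a small amount on average, then some nonzero vector is fixed exactly by all but a small fraction of them. This determines the spectral gap of every unitary representation up to absolute constants, and asymptotically when the gap is small. The proofs are self-contained and do not use the computer.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $\cS$ and with Laplacian $\Delta=\sum_{S\in\cS}(\one-S)$. We write $\spec\Delta$ for the spectrum in the full group C*-algebra, which is the union of the spectra in all unitary representations. Kazhdan's property~(T) is the statement that $0$ is an isolated point of $\spec\Delta$, see \cite{BHV,O}.

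For the automorphism groups of free groups of rank $n\geq4$, property~(T) was established with the computer \cite{KNO,KKN,N1}. Nitsche \cite{N2} then gave a proof by hand for large $n$, and Sauer and Schesler \cite{SS} developed his limit argument into a general criterion. The spectral gap grows linearly in $n$, by \cite{KKN} for $\SAut(F_n)$ and by \cite{K} for $\SL(n,\Z)$, while the number of generators grows quadratically. Property~(T) therefore only concerns vectors whose mean square displacement is $O(1/n)$. It gives the same bound for all representations without invariant vectors, and it gives no information about the spectrum above the gap.

Our goal is to describe what lies above the gap, and which representations are responsible for it. Let $z_1,\dots,z_n$ be a basis of $F_n$. We call the $z_i$ \emph{places}, and we call $z_i$ and $\inv{z}_i=z_i^{-1}$ the \emph{letters} at the place $z_i$. For letters $a,b$ at different places, $\E{ab}$ is the automorphism that maps $a$ to $ab$ and fixes the letters at the places other than that of $a$. These $4n(n-1)$ Nielsen automorphisms form a symmetric generating set $\cS_n$ of the index two subgroup $\SAut(F_n)<\Aut(F_n)$. Let $\Delta_n$ be their Laplacian and put
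\[
H_n\vcentcolon=\frac{\Delta_n}{4n},\qquad \Sigma\vcentcolon=\big\{0,1,\tfrac32,2,\tfrac52,3,\dots\big\}.
\]

\begin{theorem}\label{thm:spectrum}
Let $B,\varepsilon>0$. For all but finitely many $n$,
\begin{enumerate}
\item[(a)] every point of $\spec H_n\cap(0,B]$ is within $\varepsilon$ of $\Sigma\setminus\{0\}$, and
\item[(b)] every point of $\Sigma\cap[0,B]$ is within $\varepsilon$ of $\spec H_n$.
\end{enumerate}
The same holds for the image of $H_n$ in the full C*-algebra of $\SL(n,\Z)$, with $\Sigma$ replaced by $\{0,1,2,\dots\}$.
\end{theorem}

Thus the number of spectral gaps tends to infinity with $n$, and the Kazhdan projection is the first in a long sequence of spectral projections of $\Delta_n$ that belong to the full group C*-algebra. The theorem also applies to the product replacement walk on $n$-tuples in a finite group \cite{LP}, whose transition operator is $\one-H_n/(n-1)$. Uniformly in the group, all its eigenvalues in $[1-B/n,1]$ have the form $1-(s+o(1))/n$ with $s\in\Sigma$.

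The second result concerns individual representations. Declare some places \emph{marked} and the others \emph{free}. The generators that connect a marked place $x$ with a free place fall into three \emph{fans},
\[
\{\E{xb}\},\qquad\{\E{\inv{x}b}\},\qquad\{\E{bx},\E{b\inv{x}}\},
\]
where $b$ runs through the free letters. A \emph{standard set} $\cT\subset\cS_n$ consists of all generators between free places and, for each marked place, either the third fan or any number of the first two fans. For a unitary representation $\pi\neq0$ of $\SAut(F_n)$ let
\begin{align*}
\lambda(\pi)&\vcentcolon=\min\spec\pi(\Delta_n)=\inf_{\|\xi\|=1}\tfrac12{\textstyle\sum}_{S\in\cS_n}\|\pi(S)\xi-\xi\|^2,\\
\kappa(\pi)&\vcentcolon=\min\big\{|\cS_n\setminus\cT|\;\big|\;\cT\text{ is standard and fixes a nonzero vector}\big\}.
\end{align*}

\begin{theorem}\label{thm:gap}
For every $\varepsilon>0$ there is a $\delta>0$ with the following property. If $n\geq1/\delta$ and $\pi$ is a unitary representation of $\SAut(F_n)$ with $\min(\lambda(\pi),\kappa(\pi))\leq\delta n^2$, then
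\[
(1-\varepsilon)\,\kappa(\pi)\leq\lambda(\pi)\leq(1+\varepsilon)\,\kappa(\pi).
\]
\end{theorem}

In particular, suppose that a unit vector has mean square displacement $2q$, where $q$ is small but \emph{independent of $n$}. Then some nonzero vector is fixed by all generators except for a fraction of about $q$.

Define the \emph{level} $\ell(\pi)$ as the least $m$ for which the subgroup $\SAut(F_{n-m})$ has a nonzero fixed vector.

\begin{corollary}\label{cor:level}
There is a constant $c>0$ such that, for all but finitely many $n$, every unitary representation $\pi\neq0$ of $\SAut(F_n)$ satisfies
\[
c\,n\,\ell(\pi)\leq\lambda(\pi)\leq16\,n\,\ell(\pi).
\]
\end{corollary}

These statements apply to all quotients, in particular to $\SL(n,\Z)$. For general linear groups over finite fields, related notions of rank and level are known to control character ratios, and hence conjugation invariant random walks \cite{GH,GLT}. Corollary~\ref{cor:level} is a counterpart for infinite groups and arbitrary unitary representations.

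The proof starts from the limit $n\to\infty$ of \cite{N2}. From that paper we take the locality of the limit cocycle, a doubling argument for long words, and the concluding computation with three generators. From \cite{SS} we take the fact that weak limits of generators are commuting affine projections. Related limit constructions for $\Aut(F_\infty)$ appear in \cite{Ne}. In \cite{N2,SS} the cocycle is harmonic and is shown to vanish. Our cocycles come from eigenvectors with positive eigenvalue, and they do not vanish. We show that they are sums of contributions from single places, that such a contribution can only have energy $1$, $\frac32$ or $2$, and that the generators do not transport it from one place to another. This allows us to pass from an eigenvector in rank $n$ to an approximate eigenvector of lower energy in rank $n-1$. Both theorems follow by iterating this step.

Our results are asymptotic. Because of the limit argument, we obtain no explicit value for $\delta$ and no explicit lower bound on $n$.

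\section{Preliminaries on the Laplacian}\label{sec:preliminaries}

As in \cite{G}, we compose automorphisms from left to right. We use the relations
\begin{align}
\E{ab}^{-1}&=\E{a\inv{b}},\label{eqn:inverse}\\
\E{ab}\E{cd}&=\E{cd}\E{ab}&&\text{if }a\notin\{c,d,\inv{d}\}\text{ and }c\notin\{b,\inv{b}\},\label{eqn:commute}\\
\E{ab}\E{bc}&=\E{ac}\E{bc}\E{ab}&&\text{if $a,b,c$ are at distinct places}.\label{eqn:pentagon}
\end{align}
For places $x\neq y$, the element
\begin{equation}\label{eqn:swap}
\tau_{xy}\vcentcolon=\E{y\inv{x}}\E{xy}\E{\inv{y}x}
\end{equation}
maps $x\mapsto y$ and $y\mapsto\inv{x}$. Conjugation by it permutes the generators and exchanges the two places. The group $\Lambda_n$ of signed permutations of the basis acts on $\SAut(F_n)$ by $\sigma(\E{ab})=\E{\sigma(a)\sigma(b)}$. A group element is \emph{supported} in a set of places if it is a product of generators with both places in that set. We usually omit $\pi$ from the notation.

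Fix a place $x$. A \emph{type} $t$ at $x$ is one of the four families $t_b=\E{xb}$, $t_b=\E{\inv{x}b}$, $t_b=\E{bx}$, $t_b=\E{b\inv{x}}$, indexed by the letters $b$ not at $x$. If $b,c$ are at different places, equations~\ref{eqn:commute} and~\ref{eqn:pentagon} give
\begin{equation}\label{eqn:absorb}
t_ct_b=\gamma\,t_b\,\gamma^{-1},
\end{equation}
with $\gamma=\E{b\inv{c}}$ for the first two types and $\gamma=\E{cb}$ for the last two.

Let $A_t$ be the average of the $2(n-1)$ elements $t_b$. We write $R_x$ and $L_x$ for the averages of the first two types, and $W_x$ for the mean of the last two averages. These three elements are self-adjoint contractions, and $R_x$ commutes with $L_x$. Let $\Delta_{xy}$ be the sum of $\one-S$ over the eight generators with places $x,y$, and let $\Delta^x$ be the corresponding sum over all generators that avoid $x$. Then
\begin{equation}\label{eqn:split}
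\Delta_n=\Delta^x+4(n-1)h_x,\qquad h_x\vcentcolon=\tfrac12(\one-R_x)+\tfrac12(\one-L_x)+(\one-W_x),
\end{equation}
and $\Delta^x$ is conjugate to $\Delta_{n-1}$ by an element of $\SAut(F_n)$.

On vectors of low energy, $R_x,L_x,W_x$ will behave like commuting projections. Apart from $(1,1,1)$, only five joint eigenvalues $\alpha=(\alpha_R,\alpha_L,\alpha_W)$ will occur. We list them with the corresponding eigenvalues $e_\alpha$ of $h_x$:
\[
\begin{array}{c|ccccc}
\alpha&(0,0,1)&(1,1,0)&(1,0,0)&(0,1,0)&(0,0,0)\\\hline
e_\alpha&1&1&3/2&3/2&2
\end{array}
\]
From now on $\alpha$ ranges over these five triples. With $M^{[1]}=M$ and $M^{[0]}=\one-M$, put
\[
Q_{x\alpha}\vcentcolon=R_x^{[\alpha_R]}L_x^{[\alpha_L]}W_x^{[\alpha_W]}.
\]
Square brackets with two entries denote the commutator $[X,Y]=XY-YX$. The following lemma is the basis of both theorems.

\begin{lemma}\label{lem:key}
For every $\varepsilon>0$ there is a $\delta>0$ with the following property. Let $n\geq1/\delta$, let $\xi$ be a vector in a unitary representation of $\SAut(F_n)$, and put $\mathcal{E}=\langle H_n\xi,\xi\rangle$. If $\|H_n\xi\|^2\leq\delta n\mathcal{E}$, then
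\begin{align}
\Big|\sum_{x,\alpha}e_\alpha\|Q_{x\alpha}\xi\|^2-\mathcal{E}\Big|&\leq\varepsilon\mathcal{E},\label{eqn:key-mass}\\
\sum_{x,\alpha}\ \sum_{M\in\{R,L,W\}}\|(M_x-\alpha_M)Q_{x\alpha}\xi\|^2&\leq\varepsilon\mathcal{E},\label{eqn:key-eigen}\\
\sum_{x,\alpha}\|[H_n,Q_{x\alpha}]\xi\|^2&\leq\varepsilon\mathcal{E}.\label{eqn:key-commute}
\end{align}
\end{lemma}

\section{The setting for \texorpdfstring{$n\to\infty$}{n -> inf}}\label{sec:limit}

In this section we prove Lemma~\ref{lem:key}. Assume that it fails for some $\varepsilon$. Then for infinitely many $n$ there are counterexamples $\xi_n$, with energies $\mathcal{E}_n$, such that $\|H_n\xi_n\|^2=o(n\mathcal{E}_n)$. Invariant vectors are not counterexamples, so $\mathcal{E}_n>0$.

Each of the quadratic expressions in the lemma has the form $\langle a\xi,\xi\rangle$ for a $\Lambda_n$-invariant element $a$ of the group algebra. We may therefore replace the representation by the direct sum of its twists under $\Lambda_n$, and $\xi_n$ by the diagonal vector. Now $\SAut(F_n)\rtimes\Lambda_n$ acts, and $\Lambda_n$ fixes $\xi_n$. We rescale so that $\|(\one-S)\xi_n\|=1$ for all generators $S$. Then $\mathcal{E}_n=(n-1)/2$.

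Choose a nonprincipal ultrafilter on the set of these $n$. Consider the vector space of all sequences $(v_n)$, modulo those whose norms tend to $0$ along the ultrafilter. Every uniformly bounded sequence of operators acts on this space. This includes the elements of $G\vcentcolon=\bigcup_n\SAut(F_n)$ and of $\bigcup_n\Lambda_n$, as well as $A_t$, $h_x$ and $Q_{x\alpha}$. The bounded sequences form a Hilbert space $\cK$. The sequence $\xi=(\xi_n)$ need not lie in $\cK$, but
\[
\beta(g)\vcentcolon=(\one-g)\xi
\]
does for every $g\in G$, and $\beta(gg')=\beta(g)+g\beta(g')$.

For a finite set $I$ of places, let $\Lambda_n^I<\Lambda_n$ be the subgroup that fixes all letters at $I$, and let $P_I$ be the sequence of averaging operators over $\Lambda_n^I$. Then $P_I\xi=\xi$, the operator $P_I$ commutes with the group elements supported in $I$, and $P_IP_J=P_I$ for $I\subset J$. In subscripts we write $x$ and $xy$ for $\{x\}$ and $\{x,y\}$.

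The first lemma is the locality argument of \cite{N2}, which survives without harmonicity.

\begin{lemma}\label{lem:local}
Let $S,S'$ be generators without a common place. Then
\[
P_\emptyset\beta(S)=0,\qquad\langle\beta(S),\beta(S')\rangle=0,\qquad S'\beta(S)=\beta(S).
\]
\end{lemma}
\begin{proof}
The vector $P_\emptyset\beta(S)$ is represented by $H_n\xi_n/(n-1)$, which tends to $0$. The squared norm of this representative is the average of $\langle(\one-S_1)\xi_n,(\one-S_2)\xi_n\rangle$ over all pairs of generators. All but a fraction $O(1/n)$ of these pairs lie in the $\Lambda_n$-orbit of $(S,S')$. This gives the second equation. Finally,
\[
\|(\one-S')\beta(S)\|^2=\langle\beta(S)+\beta(S^{-1}),\beta(S')+\beta(S'^{-1})\rangle=0.\qedhere
\]
\end{proof}

Let $\cK_I\subset\cK$ be the closed subspace of vectors that are fixed by $P_I$ and by all generators avoiding $I$, and let $\hK_I\vcentcolon=\cK_I+\C\xi$. If $g$ is supported in $J$, then $g\cK_I\subset\cK_{I\cup J}$, and $\beta(g)\in\cK_J$ by Lemma~\ref{lem:local}.

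\begin{lemma}\label{lem:average}
Let $I,J$ be finite sets of places.
\begin{enumerate}
\item[(a)] For $v\in\cK_J$, the vector $P_Iv$ is the orthogonal projection of $v$ to $\cK_I$, and it equals $P_{I\cap J}v$.
\item[(b)] If $v\in\hK_J$ and $g$ is supported outside $I$, then $P_Igv=P_Iv$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Represent $v$ by $\Lambda_n^J$-invariant vectors $v_n$. The number $\langle\sigma v_n,v_n\rangle$ is the same for all $\sigma\in\Lambda_n^I$ that move $J\setminus I$ off itself, and these make up all but a fraction $O(1/n)$ of $\Lambda_n^I$. Its limit is therefore $\|P_Iv\|^2$. Choose permutations $\sigma_1,\sigma_2,\dots$ that fix $I$ pointwise and move $J\setminus I$ to pairwise disjoint sets. Then the vectors $\sigma_iv-P_Iv$ are pairwise orthogonal, whence
\[
P_Iv=\lim_{k\to\infty}\frac1k\sum_{i=1}^k\sigma_iv.
\]
The same $\sigma_i$ can be used for $I\cap J$, so $P_Iv=P_{I\cap J}v$. A generator that avoids $I$ fixes all but at most two of the $\sigma_iv$, so $P_Iv\in\cK_I$. Since $P_I$ is an orthogonal projection on $\cK$ whose range contains $\cK_I$, this proves (a).

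(b) It suffices to treat a generator $g$. For $v\in\cK_J$ the claim follows from (a), because $g$ fixes $\cK_I$ pointwise. For $v=\xi$ we have $P_I\beta(g)=P_\emptyset\beta(g)=0$.
\end{proof}

Let $t$ be a type at $x\in I$, let $b$ be a letter outside $I$, and let $v\in\hK_I$. Then $A_tv=P_It_bv$, because the two sides are averages that differ in a fraction $O(1/n)$ of their terms, and the vectors $(\one-t_c)v_n$ are uniformly bounded. Hence $A_t$ preserves $\cK_I$ and $\xi+\cK_I$. Applying this to growing sets $I$, we get
\begin{equation}\label{eqn:products}
A_{t^1}\cdots A_{t^k}v=P_I\,t^1_{b_1}\cdots t^k_{b_k}v\qquad(v\in\hK_I)
\end{equation}
for types $t^1,\dots,t^k$ at $x$ and letters $b_1,\dots,b_k$ at distinct places outside $I$. In particular,
\begin{equation}\label{eqn:h-average}
P_x\Delta_{xy}v=4h_xv\qquad(v\in\hK_x).
\end{equation}

Part (a) of the next lemma is the observation of \cite{SS} mentioned in the introduction. We include a proof, which uses the doubling argument of \cite{N2}.

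\begin{lemma}\label{lem:projections}
Let $x\in I$.
\begin{enumerate}
\item[(a)] The operators $R_x,L_x,W_x$ are commuting idempotents on $\hK_I$ and orthogonal projections on $\cK_I$. On $\hK_I$, the averages of the last two types both equal $W_x$.
\item[(b)] On $\cK_x$, the products $R_xW_x$ and $L_xW_x$ both equal the projection onto the $G$-invariant vectors of $\cK_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $A=A_t$. For $v\in\cK_I$, equations~\ref{eqn:absorb} and~\ref{eqn:products} and Lemma~\ref{lem:average} give
\[
A^2v=P_I\gamma t_b\gamma^{-1}v=P_It_bv=Av.
\]
So $A$ is an idempotent contraction on $\cK_I$, that is, an orthogonal projection. It follows that $u\vcentcolon=A^{j+1}\xi-A^j\xi$ is independent of $j\geq1$. Now apply equation~\ref{eqn:absorb} to $k$ disjoint pairs of letters. This gives
\[
A^{2k}\xi=P_I\,t_{b_1}\cdots t_{b_k}\gamma^{-1}\xi,
\]
where $\gamma$ is now a product of $k$ generators with disjoint places. By Lemma~\ref{lem:local},
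\[
k\|u\|=\|A^{2k}\xi-A^k\xi\|\leq\|\beta(\gamma^{-1})\|=\sqrt{k}.
\]
Hence $u=0$, and $A$ is idempotent on $\hK_I$.

The averages $A_+,A_-$ of the last two types commute and are adjoint to each other. On $\cK_I$ they are therefore the same projection. The vector $v=A_+\xi-A_-\xi\in\cK_I$ satisfies $2A_+v=(A_++A_-)v=v$, so it is $0$. Thus $A_+=A_-=W_x$ on $\hK_I$. The relation $\E{bx}\E{xc}=\E{bc}\E{xc}\E{bx}$, equation~\ref{eqn:products} and Lemma~\ref{lem:average}(b) show that $W_x$ commutes with $R_x$. Replacing $x$ by $\inv{x}$ shows that it commutes with $L_x$.

(b) If $v\in\cK_x$ satisfies $P_xt_bv=v$, then $t_bv=v$, because $P_x$ is an orthogonal projection and $t_b$ is unitary. So a vector $v\in\cK_x$ that is fixed by $R_x$ and $W_x$ is fixed by the three factors of $\tau_{xy}$, for every $y$. It is also fixed by all generators that avoid $x$, and hence by their conjugates under the elements $\tau_{xy}$. Thus $v$ is $G$-invariant. The converse is clear, and the case of $L_x$ is symmetric.
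\end{proof}

Let $\cK_x^\circ\subset\cK_x$ be the orthogonal complement of the $G$-invariant vectors of $\cK_x$. By Lemma~\ref{lem:projections}, the five operators $Q_{x\alpha}$ restrict to mutually orthogonal projections on $\cK_x^\circ$ whose sum is the identity. Part~(b) is the reason why $\frac12$ is missing from $\Sigma$.

Next we show that a generator cannot carry a vector of $\cK_y^\circ$ to the place $x$.

\begin{lemma}\label{lem:no-transport}
Let $S$ be a generator with places $x,y$ and let $v\in\cK_y^\circ$. Then $P_xv=P_xSv=0$.
\end{lemma}
\begin{proof}
The space $\cK_\emptyset$ consists of $G$-invariant vectors of $\cK_y$, so $P_xv=P_\emptyset v=0$. Consequently $Sv$ is orthogonal to the $G$-invariant vectors of $\cK_x$. It remains to show that $\langle Sv,u\rangle=0$ for $u\in\cK_x^\circ$. By exchanging the roles of $x$ and $y$ and applying sign changes, we may assume $S=\E{xy}$.

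Let $z$ be a third place. Equation~\ref{eqn:pentagon} for the letters $x,\inv{y},z$ gives $\E{\inv{y}z}\E{xy}=\E{xy}\E{\inv{y}z}\E{xz}$. Since $\E{\inv{y}z}$ fixes $u$, $\E{xz}$ fixes $v$, and $\E{xy}^{-1}u\in\cK_{xy}$, we obtain
\[
\langle\E{xy}v,u\rangle=\langle\E{\inv{y}z}v,\E{xy}^{-1}u\rangle\overset{\ref{eqn:products}}=\langle L_yv,\E{xy}^{-1}u\rangle.
\]
We may therefore replace $v$ by $L_yv$. Then $v$ is fixed by all $\E{\inv{y}b}$, including $\E{\inv{y}x}$. With $w\vcentcolon=\tau_{xy}v\in\cK_{xy}$ we have
\[
\E{xy}v=\E{xy}\E{\inv{y}x}v\overset{\ref{eqn:swap}}=\E{yx}w.
\]
The vector $w$ is fixed by all generators that avoid $x$, and by $\tau_{xy}\E{\inv{y}z}\tau_{xy}^{-1}=\E{\inv{x}z}$. In particular $L_xw=w$. The element $\tau_{yz}$ fixes both $w$ and $u$, and $\tau_{yz}^{-1}\E{yx}\tau_{yz}=\E{zx}$. Hence
\[
\langle\E{yx}w,u\rangle=\langle\E{zx}w,u\rangle=\langle W_xL_xw,u\rangle=\langle w,L_xW_xu\rangle=0,
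\]
where the last step is Lemma~\ref{lem:projections}(b).
\end{proof}

We can now determine the cocycle $\beta$. For each place $x$ put
\[
\theta_x\vcentcolon=\xi-R_xL_xW_x\xi\in\cK_x^\circ.
\]
Signed permutations permute the $\theta_x$ as they permute the places. All four averages $A_t$ at $x$ fix $\xi-\theta_x$, whence
\begin{equation}\label{eqn:theta}
h_x\xi=h_x\theta_x,\qquad Q_{x\alpha}\xi=Q_{x\alpha}\theta_x.
\end{equation}

\begin{lemma}\label{lem:classification}
If $S$ is a generator with places $x,y$, then $\beta(S)=(\one-S)(\theta_x+\theta_y)$.
\end{lemma}
\begin{proof}
Define a cocycle by $\beta'(g)=\beta(g)-\sum_z(\one-g)\theta_z$. The sum has only finitely many nonzero terms. By symmetry, $s\vcentcolon=\|\beta'(S)\|^2$ is the same for all generators, and we must show $s=0$. We have $\beta'(S)\in\cK_{xy}$. If $t$ is the type of $S$ at $x$, then Lemma~\ref{lem:no-transport} gives
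\[
P_x\beta'(S)=(\one-A_t)(\xi-\theta_x)-P_x(\one-S)\theta_y=0,
\]
and likewise $P_y\beta'(S)=0$. By Lemma~\ref{lem:average}(a), the values of $\beta'$ on two generators are therefore orthogonal unless the generators have the same two places.

The rest is the concluding computation of \cite{N2}. Let $X=\E{xz}$, $Y=\E{yz}$ and $Z=\E{xy}$. Since $X$ and $Y$ commute, $(\one-X)\beta'(Y)=(\one-Y)\beta'(X)$. The squared norm of this vector is
\[
\langle\beta'(Y)+\beta'(Y^{-1}),\beta'(X)+\beta'(X^{-1})\rangle=0.
\]
Thus $\beta'(XY)=\beta'(X)+\beta'(Y)$. Equation~\ref{eqn:pentagon} says $Z^{-1}XY=YZ^{-1}$, so
\[
3s=\|\beta'(XY)-\beta'(Z)\|^2=\|\beta'(YZ^{-1})\|^2=\|\beta'(Z^{-1})-\beta'(Y^{-1})\|^2=2s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By symmetry, all places contribute equally to the sums in the lemma, and $\mathcal{E}_n/n\to\frac12$. To reach a contradiction it is enough to show, for one place $x$, that
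\[
\sum_\alpha e_\alpha\|Q_{x\alpha}\xi\|^2=\tfrac12,\qquad(M_x-\alpha_M)Q_{x\alpha}\xi=0,\qquad[H_n,Q_{x\alpha}]\xi=0
\]
in the limit. The second equation follows from Lemma~\ref{lem:projections}. For the first, we sum $\|\beta(S)\|^2=1$ over the eight generators with places $x,y$. Lemmas~\ref{lem:classification} and~\ref{lem:no-transport} and equation~\ref{eqn:h-average} give
\[
8=2\langle\Delta_{xy}(\theta_x+\theta_y),\theta_x+\theta_y\rangle=16\langle h_x\theta_x,\theta_x\rangle\overset{\ref{eqn:theta}}=16\sum_\alpha e_\alpha\|Q_{x\alpha}\xi\|^2.
\]

The element $Q_{x\alpha}$ is a polynomial in the $A_t$, and these preserve $\hK_x$. For the third equation it therefore suffices to show that each sequence $[H_n,A_t]$ is bounded and vanishes on $\hK_x$. By equation~\ref{eqn:split},
\[
[H_n,A_t]=\frac{n-1}{n}[h_x,A_t]+\frac{n-2}{4n}\cdot\frac1{|\Lambda_n^x|}\sum_{\sigma\in\Lambda_n^x}\sigma\big([\Delta_{yz},t_y]\big),
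\]
where $y,z$ are two further places. This is bounded, and the first summand vanishes on $\hK_x$ by Lemma~\ref{lem:projections}. By Lemma~\ref{lem:average}(b), the second summand maps $v\in\hK_x$ to
\[
\tfrac14P_x[\Delta_{yz},t_y]v=-\tfrac14P_xt_y\Delta_{yz}v.
\]
For $v\in\cK_x$ we have $\Delta_{yz}v=0$. For $v=\xi$ we use $\Delta_{yz}\xi\in\cK_{yz}$ and find
\[
P_xt_y\Delta_{yz}\xi=P_xt_yP_{xy}\Delta_{yz}\xi=P_xt_yP_y\Delta_{yz}\xi=4P_xt_yh_y\theta_y.
\]
This is $0$ by Lemma~\ref{lem:no-transport}, since $h_y\theta_y\in\cK_y^\circ$.
\end{proof}

\section{Proof of the main results}

We return to finite $n$. Passing from a representation to its ultrapower does not change the spectra of self-adjoint elements of the group algebra, and it turns every spectral value into an eigenvalue. In statements about spectra we may therefore work with exact eigenvectors.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
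(a) Let $\lambda_n\in\spec H_n$ be positive, and suppose that $\lambda_n\to\lambda<\infty$ along a subsequence. A unit eigenvector $\xi$ for $\lambda_n$ has $\mathcal{E}=\lambda_n$ and $\|H_n\xi\|^2=\lambda_n\mathcal{E}$. So Lemma~\ref{lem:key} applies with an $\varepsilon$ that tends to $0$ as $n\to\infty$. By equation~\ref{eqn:key-mass}, $\sum_{x,\alpha}\|Q_{x\alpha}\xi\|^2\geq\lambda_n/3$ for large $n$. Comparing this with equations~\ref{eqn:key-eigen} and~\ref{eqn:key-commute}, we find $x,\alpha$ such that $\eta=Q_{x\alpha}\xi$ is nonzero and
\[
\|(H_n-\lambda_n)\eta\|=o(\|\eta\|),\qquad\|(M_x-\alpha_M)\eta\|=o(\|\eta\|)\quad(M=R,L,W).
\]
By equation~\ref{eqn:split}, the number $\lambda_n-e_\alpha$ is within $o(1)$ of $\spec H_{n-1}$.

Let $\Sigma'\subset[0,\infty)$ be the set of all subsequential limits of points of $\spec H_n$. We have shown that $\lambda-e\in\Sigma'$ for some $e\in\{1,\frac32,2\}$. In particular $\lambda\geq1$. By induction on the integer part, $\Sigma'$ is contained in the monoid generated by $1,\frac32,2$, which is $\Sigma$. Statement (a) follows by compactness. In a representation of $\SL(n,\Z)$ we have $R_x=L_x$. This forces $\alpha_R=\alpha_L$ above, so that $e\in\{1,2\}$.

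(b) Fix $j\geq0$. Let $x=z_{j+1}$ and let $U<F_n$ be generated by all places other than $x$. The group $\SAut(F_n)$ acts on the elements and on the subsets of $F_n$. Consider the orbit of
\[
\omega=(z_1,\dots,z_j)\qquad\text{or}\qquad\omega=(z_1,\dots,z_j,xU),
\]
and put $e=j$, respectively $e=j+\frac32$. Disregard the boundedly many generators with both places among $z_1,\dots,z_{j+1}$. Of the other generators, the entry $z_i$ is moved exactly by the $\E{z_ib}$ and $\E{\inv{z}_ib}$, and the images $z_ib$ and $\inv{b}z_i$ are distinct. The coset $xU$ is moved exactly by the $\E{\inv{x}b}$, $\E{bx}$ and $\E{b\inv{x}}$. The first family gives the distinct cosets $\inv{b}xU$. The other two give cosets of pairwise distinct subgroups different from $U$. So $4ne+O(1)$ generators move $\omega$, and with $O(1)$ exceptions the images are distinct. In the permutation representation on the orbit, the basis vector $\xi_\omega$ therefore satisfies
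\[
\|(H_n-e)\xi_\omega\|=O(n^{-1/2}).
\]
For $\SL(n,\Z)$ we use the first $j$ standard basis vectors of $\Z^n$. Each image then occurs twice, which does not affect the estimate.
\end{proof}

\begin{remark}
For $\SL(n,\Z)$ and $j=1$, the vector $\xi_\omega$ is a variant of the test vector with which \.Zuk bounded the Kazhdan constant from above, see \cite{K}.
\end{remark}

For Theorem~\ref{thm:gap} we repeat the descent a number of times that is linear in $n$. We must also keep track of the fans that almost fix the vector. Both are achieved by descending through the Laplacians $\Delta_\cT\vcentcolon=\sum_{S\in\cT}(\one-S)$ of standard sets. Standard sets are symmetric, so $\Delta_\cT$ is positive and its kernel consists of the vectors fixed by $\cT$.

\begin{lemma}\label{lem:descent}
For every $\varepsilon>0$ there is a $\delta>0$ with the following property. Let $\cT$ be a standard set with $r\geq1/\delta$ free places and $k\leq\delta r$ fans, and let $4r\mu\in\spec\pi(\Delta_\cT)$ with $0<\mu\leq\delta r$. Then there is a standard set $\cT'\subset\cT$, with at least $r-1$ free places and at most $k+2$ fans, such that $|\cT\setminus\cT'|\geq2r$ and
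\[
\min\spec\pi(\Delta_{\cT'})\leq4r\mu-(1-\varepsilon)|\cT\setminus\cT'|.
\]
\end{lemma}
\begin{proof}
In this proof the constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $\delta\to0$, uniformly in all other data. We call a generator free if both its places are free. The free generators generate a copy of $\SAut(F_r)$, and we write $H$ for the corresponding element $H_r$. A fan $f\subset\cT$ has $4rw_f$ elements, with $w_f\in\{\frac12,1\}$. Let $M_f$ be their average. Then
\[
\frac{\Delta_\cT}{4r}=H+D,\qquad D\vcentcolon=\sum_fw_f(\one-M_f).
\]
We may assume that $(H+D)\xi=\mu\xi$ for a unit vector $\xi$. Put $a_f=\langle(\one-M_f)\xi,\xi\rangle$, and let $d^2$ be the mean of $\|(\one-S)\xi\|^2$ over the free generators. Then $\sum_fa_f\leq2\mu$ and $d^2\leq2\mu/(r-1)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:errors}
\sum_f\big(d^2+d\sqrt{a_f}+a_f/r\big)=O(\sqrt\delta\,\mu).
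\end{equation}

We need one estimate for commutators. Let $T$ be uniformly distributed in $f$, and let $g$ be a random word in the generators, independent of $T$. Suppose that they commute outside an event $\Omega$ whose conditional probability is at most $p$, both given $g$ and given $T$. We have $\|[T,g]\xi\|\leq2\|(\one-T)\xi\|+2\|(\one-g)\xi\|$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:commutator}
\Ex\|[M_f,g]\xi\|^2\leq p\,\Ex\big(1_\Omega\|[T,g]\xi\|^2\big)\leq8p^2\big(2a_f+\Ex\|(\one-g)\xi\|^2\big).
\end{equation}

\emph{Case 1: $\langle H\xi,\xi\rangle\geq\mu/2$.} In this case we mark a new place. Since $0\leq D\leq2k$,
\[
\|H\xi\|^2\leq2\mu^2+2\|D\xi\|^2\leq2\mu^2+4k\mu\leq12\,\delta r\langle H\xi,\xi\rangle.
\]
So Lemma~\ref{lem:key} applies to the free places, with an error $o(1)$. We form the elements $Q_{x\alpha}$ in the copy of $\SAut(F_r)$.

Each $Q_{x\alpha}$ is a signed sum of at most eight monomials in $R_x,L_x,W_x$. Each monomial is the mean of a random word $g$ of length at most $3$, with support in at most four places. If $x$ is a uniformly random free place, then each of these places is uniformly distributed, and $\Ex\|(\one-g)\xi\|^2=O(d^2)$. An element of $f$ commutes with $g$ unless its free place is one of them. Hence equation~\ref{eqn:commutator} applies with $p=4/r$, and
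\[
\sum_{x,\alpha}\|[D,Q_{x\alpha}]\xi\|^2=O\Big(rk\sum_f\frac{a_f+d^2}{r^2}\Big)=O(\delta\mu).
\]
Together with Lemma~\ref{lem:key}, this yields $x,\alpha$ such that $\eta=Q_{x\alpha}\xi$ is nonzero and
\[
\|(H+D-\mu)\eta\|=o(\|\eta\|),\qquad\|(M_x-\alpha_M)\eta\|=o(\|\eta\|)\quad(M=R,L,W).
\]
Let $\cT'$ be obtained by marking $x$, keeping those fans at $x$ for which $\alpha_M=1$, and deleting from the old fans the generators that involve $x$. By the list of the five triples $\alpha$, the set $\cT'$ is standard. It has at most two new fans, and
\[
4(r-1)e_\alpha\leq|\cT\setminus\cT'|\leq4(r-1)e_\alpha+4k.
\]
The averages over the discarded fans at $x$ almost annihilate $\eta$. The other discarded generators contribute a positive operator to $\Delta_\cT$. Hence
\[
\langle\Delta_{\cT'}\eta,\eta\rangle\leq\big(4r\mu-4re_\alpha+o(r)\big)\|\eta\|^2,
\]
which proves the claim in this case.

\emph{Case 2: $\langle D\xi,\xi\rangle\geq\mu/2$.} In this case we delete a fan. Put $\eta_f=(\one-M_f)\xi$. We first bound these vectors from below.

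The operator $M_f$ is the real part of the average $A$ of a type $t$ over the free letters, and $\operatorname{Re}(A^2)=(\operatorname{Re}A)^2-(\operatorname{Im}A)^2\leq M_f^2$. For independent random free letters $b,c$ we therefore have
\[
\|\eta_f\|^2=2a_f-\langle(\one-M_f^2)\xi,\xi\rangle\geq2a_f-\tfrac12\Ex\|(\one-t_ct_b)\xi\|^2.
\]
The letters $b,c$ are at the same place with probability $1/r$. Otherwise equation~\ref{eqn:absorb} holds, with $\gamma$ a uniformly distributed free generator. So the expectation is at most $(\sqrt{2a_f}+2d)^2+8a_f/r$. By equation~\ref{eqn:errors},
\[
N\vcentcolon=\sum_fw_f\|\eta_f\|^2\geq(1-o(1))\langle D\xi,\xi\rangle.
\]
Applying the Cauchy--Schwarz inequality to the positive operators $\one-M_f$, we get
\begin{equation}\label{eqn:fan-energy}
\sum_fw_f\langle(\one-M_f)\eta_f,\eta_f\rangle\geq\frac{N^2}{\langle D\xi,\xi\rangle}\geq(1-o(1))N.
\end{equation}

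Next we show that the $\eta_f$ are approximate eigenvectors. Elements of two different fans of a standard set commute unless they have the same free place. Equation~\ref{eqn:commutator} with $p=1/r$ therefore gives
\[
\sum_f\|[D,M_f]\xi\|^2=O\Big(k\sum_{f\neq f'}\frac{a_f+a_{f'}}{r^2}\Big)=O(\delta^2\mu).
\]
Let $T$ be uniform in $f$, and let $S$ be uniform among the $8(r-1)$ free generators that share a place with $T$. Then $S$ is a uniform free generator, and
\[
\|[H,M_f]\xi\|\leq2\|\Ex[S,T]\xi\|\leq2\|v\|+4d,\qquad v\vcentcolon=\Ex\,(\one-S)(\one-T)\xi.
\]
With an independent copy $(S',T')$ of $(S,T)$,
\[
\|v\|^2=\Ex\big\langle(\one-T)\xi,(\one-S^{-1})(\one-S')(\one-T')\xi\big\rangle.
\]
If $S$ and $S'$ have no common place, then $S$ commutes with $S'$ and $T'$, and the inner product has absolute value at most $4\|(\one-T)\xi\|\|(\one-S)\xi\|$. The opposite event has probability at most $4/r$ given either pair. Hence $\|v\|^2=O(d\sqrt{a_f}+a_f/r)$. By equation~\ref{eqn:errors}, we conclude that
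\[
\sum_f\|(H+D-\mu)\eta_f\|^2=\sum_f\|[H+D,M_f]\xi\|^2=o(\mu)=o(N).
\]
Combining this with equation~\ref{eqn:fan-energy} gives
\[
\sum_f\big\langle\big(H+D-w_f(\one-M_f)-\mu+w_f\big)\eta_f,\eta_f\big\rangle\leq o(1)\sum_f\|\eta_f\|^2.
\]
So for some $f$ with $\eta_f\neq0$, the standard set $\cT'=\cT\setminus f$ satisfies
\[
\langle\Delta_{\cT'}\eta_f,\eta_f\rangle\leq\big(4r\mu-4rw_f+o(r)\big)\|\eta_f\|^2.
\]
Since $|\cT\setminus\cT'|=4rw_f\geq2r$, this finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume $\varepsilon\leq\frac12$. Choose $\delta$ much smaller than $\varepsilon$ and than the constant of Lemma~\ref{lem:descent}. Since trivially $\lambda(\pi)\leq2\kappa(\pi)$, the assumption implies $\lambda(\pi)\leq2\delta n^2$.

For the lower bound, start with $\cT=\cS_n$ and apply Lemma~\ref{lem:descent} to $\min\spec\pi(\Delta_\cT)$ as long as this number is positive. During the first $4\delta n+1$ steps we have $r\geq n/2$, $k=O(\delta n)$ and $\mu\leq\delta n$, so the lemma remains applicable. Each step lowers the bottom of the spectrum by at least $n/2$. After at most $4\delta n$ steps we therefore reach a standard set $\cT$ with $0\in\spec\pi(\Delta_\cT)$ and
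\[
(1-\varepsilon)|\cS_n\setminus\cT|\leq\lambda(\pi).
\]
This spectrum contains no point of the interval $(0,r)$, because one more application of the lemma would then produce a negative spectral value. So $0$ is an eigenvalue, and $\cT$ fixes a nonzero vector. Thus $(1-\varepsilon)\kappa(\pi)\leq\lambda(\pi)$.

For the upper bound, let $\cT$ realize $\kappa(\pi)\leq4\delta n^2$, with $m$ marked places, $r=n-m$ free places and a fixed unit vector $\xi$. The fans omitted at each marked place contain at least $4r$ generators, and the $4m(m-1)$ generators between marked places are omitted as well. Hence
\begin{equation}\label{eqn:count}
\kappa(\pi)\geq4m(n-1),
\end{equation}
and $m\leq2\delta n$. Let $f$ be an omitted fan, let $t$ be a type belonging to it, and let $y_1,\dots,y_r$ be the free places. By equations~\ref{eqn:absorb} and~\ref{eqn:swap}, all nonempty products $t_{y_i}\cdots t_{y_j}$ and all $t_b$ with $b$ free are conjugate under the group generated by the free generators. This group fixes $\xi$. So the inner product of any two of the $r+1$ unit vectors $t_{y_1}\cdots t_{y_j}\xi$, $0\leq j\leq r$, has real part $\langle M_f\xi,\xi\rangle$. The squared norm of their sum is nonnegative, whence $\langle M_f\xi,\xi\rangle\geq-1/r$. It follows that
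\[
\lambda(\pi)\leq\langle\Delta_n\xi,\xi\rangle\leq\Big(1+\frac1r\Big)\kappa(\pi)+4m^2\overset{\ref{eqn:count}}\leq\Big(1+\frac1r+\frac m{n-1}\Big)\kappa(\pi).
\]
This is at most $(1+\varepsilon)\kappa(\pi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
At most $8n\ell(\pi)$ generators lie outside $\SAut(F_{n-\ell(\pi)})$, which gives the upper bound. Let $\delta$ be the constant of Theorem~\ref{thm:gap} for $\varepsilon=\frac12$. If $\lambda(\pi)>\delta n^2$, then $\lambda(\pi)\geq\delta n\ell(\pi)$. Otherwise $\kappa(\pi)\leq2\lambda(\pi)$. A standard set with $m$ marked places generates a group that contains a conjugate of $\SAut(F_{n-m})$, so equation~\ref{eqn:count} gives $\lambda(\pi)\geq2(n-1)\ell(\pi)$.
\end{proof}

\begin{question}
Theorem~\ref{thm:gap} holds up to spectral values of $H_n$ that are linear in $n$, whereas Theorem~\ref{thm:spectrum} concerns a fixed interval $[0,B]$. How fast can $B$ grow with $n$ before the gaps in $\spec H_n$ close?
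\end{question}

\end{document}
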